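\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption (A)}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathbb S}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\mm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}

\title{Brownian motion on an exactly solvable random carpet:\\
scaling limits of tree-weighted planar maps with large faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Boltzmann planar maps whose face weights have a heavy tail of index $\alpha\in(1,2)$ and which are also weighted by their number of spanning trees. As the size $n$ of the map grows, the effective resistance metric divided by $n^{1/\alpha-1/2}$ converges, without extraction of a subsequence, to a universal random compact metric space of Hausdorff dimension $2\alpha/(2-\alpha)$. Simple random walk, accelerated by $n^{1/\alpha+1/2}$, converges to a diffusion on this space, whose spectral dimension is $4\alpha/(\alpha+2)$. Topologically, the space is a gluing of the Brownian tree with an independent stable looptree. For $\alpha>4/3$, it is a Sierpi\'nski carpet.
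\end{abstract}

\section{Introduction}

This article determines the scaling limit of random walk, together with its exact exponents, on a family of random planar maps whose continuum limits include Sierpi\'nski carpets.

Le Gall and Miermont \cite{LGM} discovered that heavy-tailed face weights take Boltzmann planar maps out of the universality class of the Brownian map. Such maps keep macroscopic holes in the limit, and they describe the clusters of critical statistical physics models on random surfaces. Curien, Miermont and Riera \cite{CMR} later proved that the limit for the graph distance is unique, and that it is a Sierpi\'nski carpet in the dilute phase. Less is known about diffusion on surfaces with holes. For the maps of \cite{LGM}, the walk is recurrent \cite{BS} and subdiffusive \cite{CM}, but its exponents have not been computed.

The difficulty is not special to maps. Resistances can be computed on trees, on looptrees \cite{Archer} and on many finitely ramified fractals, because the current has to pass through a few cut points. A carpet has no local cut points. Brownian motion on the standard carpet was constructed by Barlow and Bass \cite{BB}. Its uniqueness \cite{BBKT} and the convergence of resistances \cite{CC} came much later, and its spectral dimension is known only numerically. For critical planar percolation, the convergence of the walk was proved recently \cite{DMMY}, again with an exponent whose value is unknown.

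Here we multiply the Boltzmann weight of a map by its number of spanning trees. When faces are small, this is the classical tree-weighted model. It has spectral dimension $2$ \cite{GM}, and its random walk is described by Liouville quantum gravity \cite{Holden,OAI}. We instead give a face of degree $k$ a weight of order $k^{-\alpha-1}$, with $\alpha\in(1,2)$. Let $M_n$ be the resulting random map with $n+1$ vertices and let $R$ be its effective resistance metric. Our results are as follows.

Theorem \ref{thm:metric} states that, in the Gromov--Hausdorff sense,
\[
\Bigl(V(M_n),\ \frac{R}{c_1n^{1/\alpha-1/2}}\Bigr)\ \xrightarrow[n\to\infty]{(d)}\ (\bM,D),
\]
where $c_1$ is explicit and the law of the limit depends only on $\alpha$. The volume measures converge as well. Theorem \ref{thm:dim} shows that $\bM$ has Hausdorff dimension $2\alpha/(2-\alpha)$. By Theorem \ref{thm:walk}, simple random walk on $M_n$, run at speed $c_2n^{1/\alpha+1/2}$, converges to a diffusion on $\bM$. Its heat kernel satisfies, at almost every point,
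\[
p_t(x,x)=t^{-d_s/2+o(1)}\quad\text{as }t\downarrow0,\qquad\text{with}\quad d_s=\frac{4\alpha}{\alpha+2}.
\]
Finally, Theorem \ref{thm:topo} identifies the topology of $\bM$ and shows that it is a Sierpi\'nski carpet when $\alpha>4/3$. We know of no earlier model of random graphs that converges to a carpet and whose polynomial resistance exponent can be computed.

The limit can be described informally. Take the Brownian tree and an independent stable tree of index $\alpha$, both parametrized by the circle. Cut the Brownian tree at the points of a Poisson process of intensity $\nu$ per unit length, as in \cite{AP}. Two fragments face each other across some branches of the stable tree. Join them by a conductance equal to $\nu$ times the total length of these branches. The metric $D$ is the limit of the effective resistance of this network as $\nu\to\infty$.

The proof starts from Mullin's bijection \cite{Mullin}. It turns $M_n$, equipped with a uniform spanning tree $T$, into a uniform plane tree and an independent dissection of a polygon, of the kind studied by Kortchemski \cite{K1,K2}. This is a heavy-tailed analog of the mating of trees \cite{DMS}. Kirchhoff's formula expresses $R(x,y)$ as the conditional expectation, given the map, of an explicit sum along the branch of $T$ from $x$ to $y$. This suggests the exponent. It does not give convergence, because we have no control of the conditioning in the limit.

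To get around this, we contract the edges of $T$ in random order until only the macroscopic structure remains. The suitably normalized resistance is a martingale along this process, and the main step is to prove that the martingale hardly moves. This follows from a general inequality for finite graphs (Proposition \ref{prop:general}) and a multiscale estimate for dissections. Martingales of this type have been used in the analysis of algorithms \cite{Schild,DW}. The passage from resistances to random walks uses the theory of Kigami \cite{Kig1,Kig2} and Croydon \cite{Croydon}. Our use of the theorems of Moore and Whyburn follows \cite{LGP,CMR}.

The factor counting spanning trees is essential to the method. We prove nothing about the unweighted maps of \cite{LGM}, and we do not consider the graph distance on $M_n$.

Section \ref{sec:model} defines the model, and Section \ref{sec:coding} gives its coding and the estimates on dissections. Section \ref{sec:elec} contains the electrical identities. Tightness is proved in Section \ref{sec:tight}, and Section \ref{sec:coarse} reduces the resistance to that of a finite network. The limit theorems are in Section \ref{sec:asympt} and the topology is studied in Section \ref{sec:topo}. Section \ref{sec:disc} discusses the exponents and some open questions.

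\subsection*{Notation}
We fix $\alpha\in(1,2)$ and set
\[
\theta=1-\frac1\alpha,\qquad \delta=\frac1\alpha-\frac12,
\]
so that $\theta,\delta>0$ and $\theta+\delta=1/2$. The letter $K$ denotes a finite constant that may change from line to line. It may depend on the weights and on exponents that have been fixed, but not on $n$, which is always assumed large. Graphs may have loops and multiple edges, and all edges have unit resistance. In a tree, $[x,y]$ is the path from $x$ to $y$. In a cyclic group, $|i-j|$ is the cyclic distance. We write $\Sc=\mathbb R/\Z$.

\section{Tree-weighted Boltzmann laws}\label{sec:model}

Let $(q_k)_{k\ge1}$ be nonnegative numbers. For a rooted planar map $\mm$ having $\tau(\mm)$ spanning trees, put
\[
W(\mm)=\tau(\mm)\prod_{f\text{ face of }\mm}q_{\deg f}.
\]
The following assumption holds throughout.

\begin{assumption}
We have $q_1=q_2=0$, $q_k\sim c\,k^{-\alpha-1}$ for some $c>0$, and $\sum_k(k-1)q_k=1$.
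\end{assumption}

The last condition expresses criticality. It can always be achieved by multiplying the sequence by a constant. A map with $n+1$ vertices and positive weight has at most $3n$ edges. We let $M_n$ be chosen among these maps with probability proportional to $W$.

Set $\mu_j=q_{j+1}$ for $j\geq1$ and $\mu_0=1-\sum_kq_k$. Then $\mu$ is a probability distribution with mean $1$, and its generating function $\varphi$ satisfies, as $z\uparrow1$,
\begin{equation}\label{eq:phi}
\varphi(z)-z\sim c\,\Gamma(-\alpha)(1-z)^\alpha,\qquad 1-\varphi'(z)\sim \alpha c\,\Gamma(-\alpha)(1-z)^{\alpha-1}.
\end{equation}
Our normalizing constants are
\[
c_0=\frac{(2/\mu_0)^\theta}{(c\,\Gamma(-\alpha))^{1/\alpha}},\qquad c_1=\frac{\sqrt2}{c_0},\qquad c_2=2\Bigl(\frac2{\mu_0}-1\Bigr)c_1,\qquad a_n=c_1n^\delta .
\]

\section{Coding maps with dissections}\label{sec:coding}

\subsection{Mullin's bijection}

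Consider a map with $n+1$ vertices, equipped with a spanning tree $T$ and rooted at an oriented edge \emph{of $T$}. We choose this object with probability proportional to $\prod_fq_{\deg f}$. We will see below that this change of rooting is harmless.

Cutting the sphere along $T$ produces a polygon with $N=2n$ sides. Its corners and sides are indexed by $\Z/N\Z$, side $i$ joining corners $i-1$ and $i$. We write $\pi(i)$ for the vertex of the map at corner $i$. The edges outside $T$ become noncrossing diagonals, which we call \emph{chords}, and they form a dissection of the polygon. The edges of $T$ define a noncrossing perfect matching of the sides. This correspondence is a bijection \cite{Mullin} and it preserves face degrees. Hence:
\begin{itemize}
\item the matching is uniform, so that $T$ is a uniform plane tree with $n$ edges;
\item the dissection is independent of the matching and has probability proportional to $\prod_fq_{\deg f}$. In particular, its law is invariant under rotations.
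\end{itemize}
The dual tree of the dissection, rooted at side $0$, is a Galton--Watson tree with offspring distribution $\mu$ conditioned to have $N-1$ leaves \cite[Section 1.2]{K2}. Its leaves are the sides $1,\dots,N-1$.

We write $G$ for the map with its root and tree forgotten, and with its vertices and half-edges labeled uniformly at random. \emph{Given $G$, the tree $T$ is a uniform spanning tree of $G$.} The proofs go back and forth between this description and the previous one.

An \emph{arc} is a set of consecutive sides, and its length is its cardinality. An arc is \emph{enclosed} if a chord joins its two end corners. Let $h(i,j)$ be the number of chords separating sides $i$ and $j$. If $e\in T$ has sides $i$ and $j$, the number of edges of $G$ joining the two components of $T\setminus e$ is
\begin{equation}\label{eq:kappa}
\kappa(e)=1+h(i,j).
\end{equation}
The \emph{span} of $e$ is $|i-j|$. The \emph{small component} of $e$ is the component of $T\setminus e$ that has $|i-j|$ corners, with an arbitrary convention in case of a tie. It has $(|i-j|+1)/2$ vertices.

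The number of noncrossing matchings of $2l$ points is of order $4^l(1+l)^{-3/2}$. Thus two given sides at distance $\ell$ are matched with probability at most $K\ell^{-3/2}$. Throughout, $x_1,x_2,\dots$ are independent uniform vertices, which we call \emph{marks}. If $e\in[x_1,x_2]$, its small component contains $x_1$ or $x_2$. Therefore
\begin{equation}\label{eq:spans}
\E\bigl[\#\{e\in[x_1,x_2]:e\text{ has span }\ell\}\bigr]\le K\ell^{-1/2}.
\end{equation}

\subsection{Limits of the coding functions}\label{sec:known}

For a continuous function $g\ge0$ on $[0,1]$ vanishing at both ends, let
\[
d_g(s,t)=g(s)+g(t)-2\min_{[s\wedge t,s\vee t]}g .
\]
This is a pseudo-metric on $\Sc$, and the quotient $\mathcal T_g$ is a real tree. Let $\be$ be a normalized Brownian excursion. Independently, let $X$ be the normalized excursion of the spectrally positive L\'evy process with Laplace exponent $u^\alpha$, and let $H$ be its height process. The process $H$ is H\"older continuous with any exponent less than $\theta$ \cite{DLG1}. We have, for the uniform norm,
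\begin{equation}\label{eq:coding}
\Bigl(\frac{d_T(\pi(\lfloor Ns\rfloor),\pi(\lfloor Nt\rfloor))}{\sqrt{2n}},\ \frac{h(\lfloor Ns\rfloor,\lfloor Nt\rfloor)}{c_0n^\theta}\Bigr)_{s,t}\ \xrightarrow[n\to\infty]{(d)}\ (d_\be,d_H).
\end{equation}
The convergence of the first coordinate is due to Aldous \cite{Aldous}. For the second, let $Z$ be the number of vertices of the dual tree and let $B=(c\,\Gamma(-\alpha)Z)^{1/\alpha}$. Kortchemski \cite{K1} proves that its Lukasiewicz path divided by $B$ and its height function divided by $Z/B$, with time scaled by $Z$, converge jointly to $(X,H)$. Moreover, the first $k$ vertices in depth-first order include $\mu_0k+o(n)$ leaves, uniformly in $k$ and in probability. This follows from large deviations, since the conditioning event has polynomial probability. As $h(i,j)+2$ is the distance between two distinct leaves $i$ and $j$, we get \eqref{eq:coding}. In particular, $n^{-\theta}\max_e\kappa(e)$ is tight.

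The usual moment bounds for the contour function \cite[Section 2]{LGM2} and Kolmogorov's criterion show that, for every $\eps\in(0,1/2)$,
\begin{equation}\label{eq:holder}
d_T(\pi(i),\pi(j))\le\Xi_\eps\sqrt n\,(|i-j|/n)^{1/2-\eps}\qquad\text{for all }i,j,
\end{equation}
where every moment of $\Xi_\eps$ is bounded in $n$.

The corners $0,\dots,k$ visit $1+(k+d_T(\pi(0),\pi(k)))/2$ vertices. By the count of leaves above and the bound $\max h=o(n)$, they carry $2(1/\mu_0-1)k+o(n)$ ends of chords. We draw three consequences.

First, the uniform measure on vertices and the normalized degree measure are both images under $\pi$ of measures on corners that converge, after scaling, to Lebesgue measure on $\Sc$. Second, the first corners of $x_1,x_2,\dots$, divided by $N$, converge to uniform variables $t_1,t_2,\dots$ that are independent of each other and of the limits in \eqref{eq:coding}. Third, the number of edges is $(2/\mu_0-1)n+o(n)$ in probability, and it is at most $3n$. Rooting at an arbitrary edge rather than at an edge of $T$ biases the law of $G$ by the number of edges, so the two laws are at total variation distance $o(1)$. We may therefore study $G$ in place of $M_n$.

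\subsection{Local estimates for dissections}

We compare the dissection with a \emph{free model} on $\Z$. Call a \emph{block} a sequence of independent variables with law $\mu$, stopped at its first zero. Concatenate independent blocks indexed by $\Z$, and call leaf $i$ the zero that ends block $i$. An interval $I\subset\Z$ with at least two elements is \emph{enclosed} if some stretch of the concatenation is the depth-first offspring sequence of a tree and has $I$ as its set of leaves. The enclosed subintervals of an interval $J$ depend only on the blocks indexed by $J$. Disjoint intervals thus give independent configurations.

\begin{lemma}\label{lem:free}
Let $J$ be an arc of length at most $9N/10$. The law of the family of enclosed subarcs of $J$ is bounded above by $K$ times the corresponding law in the free model.
\end{lemma}

\begin{proof}
Assign to a block $(k_1,\dots,k_r)$ the value $\sum_l(k_l-1)\ge-1$. This variable is centered and aperiodic, and its tail is asymptotic to a constant times $x^{-\alpha}$. Let $S$ be the associated random walk. The offspring sequence of the dual tree consists of $N-1$ blocks conditioned on the event that $S$ first hits $-1$ at time $N-1$. By the cyclic lemma, a uniform cyclic shift of these blocks has the law of $N-1$ blocks conditioned on $S_{N-1}=-1$. Under the latter law, the first $|J|$ blocks have a density at most
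\[
\sup_x\P(S_{N-1-|J|}=x)\big/\P(S_{N-1}=-1)\le K,
\]
by the local limit theorem. For at least $N/10$ of the shifts, these blocks are consecutive in the original order. By rotation invariance, each such shift gives the law we want to bound.
\end{proof}

In the free model, the enclosed intervals containing $0$ are nested. Let $\sigma_1<\sigma_2<\cdots$ be their lengths, and let $\sigma_0=1$.

\begin{lemma}\label{lem:renewal}
\textup{(i)} For $u\geq 1$ and $m\ge1$, we have $\P(\sigma_u>m)\le Kum^{-\theta}$.

\textup{(ii)} Fix $b\in(2,1/\theta)$. If $n^{-\theta}\le v_0\le v_1/2$ and $v_1\le1$, then
\[
\P\bigl(\sigma_u>n(un^{-\theta})^b\text{ for every integer }u\in[v_0n^\theta,v_1n^\theta]\bigr)\le Kv_0v_1^{-b\theta}.
\]
\end{lemma}

\begin{proof}
Take a finite tree with a distinguished leaf at height $u$. The probability that it is the tree of the $u$th interval, with leaf $0$ distinguished, is the product of the offspring probabilities of its other vertices. This is the law of a spine of $u$ vertices with size-biased offspring, carrying independent Galton--Watson trees. Hence $\sigma$ is a random walk. Its step $\zeta$ satisfies $\E[z^\zeta]=\varphi'(L(z))$, where $L$ is the generating function of the number of leaves of a Galton--Watson tree. Since $\varphi(L)-L=\mu_0(1-z)$, formula \eqref{eq:phi} gives $1-\E[z^\zeta]\le K(1-z)^\theta$. Taking $z=e^{-1/m}$, we obtain
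\begin{equation}\label{eq:trunc}
\E[\zeta\wedge m]\le Km^{1-\theta}.
\end{equation}
Part (i) follows from Markov's inequality.

For (ii), let $u_0\le u_1$ be the smallest and largest integers in the range. Put $\psi(u)=n(un^{-\theta})^b\geq1$ and $U=\inf\{u\ge u_0:\sigma_u\le\psi(u)\}$, and set $f(u)=\E[U\wedge u]$. Let $u\geq u_0$. On $\{U>u\}$, we have $1+\sum_{k\le U\wedge u}\zeta_k\wedge\psi(u)\ge\psi(u)$. Wald's identity and \eqref{eq:trunc} then give
\[
f(u+1)-f(u)=\P(U>u)\le K\psi(u)^{-\theta}f(u).
\]
Because $b\theta<1$, we have $\sum_{1\leq u\le n^\theta}\psi(u)^{-\theta}\le K$. Thus $f(u_1)\le Ku_0$, and
\[
\P(U>u_1)\le Ku_0\psi(u_1)^{-\theta}\le Kv_0v_1^{-b\theta}.\qedhere
\]
\end{proof}

For an arc $I$ and $i\in I$, let $g_I(i)$ be the number of enclosed subarcs of $I$ containing $i$.

\begin{lemma}\label{lem:window}
Fix an integer $p\geq1$. For every arc $I$ of length $v\le n$,
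\[
\Bigl\|\sum_{i\in I}(1+g_I(i))^{-1/2}\Bigr\|_p\le Kv^{1-\theta/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:free}, we may use the free model with $I=\{1,\dots,v\}$. If $g$ counts the enclosed intervals of length at most $d$ containing a given site, Lemma \ref{lem:renewal}(i) gives $\P(g<u)\le Kud^{-\theta}$. Hence $\E[(1+g)^{-1/2}]\le Kd^{-\theta/2}$.

Let $1=i_0\le i_1\le\dots\le i_p\le i_{p+1}=v$. Put $\gamma_k=1+i_{k+1}-i_k$ and $d_k=(\gamma_{k-1}\wedge\gamma_k)/3$. Around $i_k$, keep only the intervals of length at most $d_k$. For different $k$, these lie in disjoint parts of $I$. Therefore
\[
\E\Bigl[\prod_{k=1}^p(1+g_I(i_k))^{-1/2}\Bigr]\le K\prod_{k=1}^pd_k^{-\theta/2}\le Kv^{-p\theta/2}\prod_{k=0}^p(v/\gamma_k)^\theta.
\]
Since $\theta<1$, the last product sums to at most $Kv^p$ over $i_1,\dots,i_p$.
\end{proof}

\section{Spanning trees and electrical networks}\label{sec:elec}

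In this section, $G$ is an arbitrary fixed finite connected graph, $T$ is a uniform spanning tree, and $x\ne y$ are two vertices. For an edge $e$ that is not a loop, let $r(e)$ be the effective resistance between its ends. Let $\iota(e)$ be the absolute value of the current through $e$ when a unit current flows from $x$ to $y$.

We use the following classical facts \cite[Chapters 2 and 4]{LP}. We have $\P(e\in T)=r(e)$ and
\begin{equation}\label{eq:current}
\iota(e)\le\P(e\in[x,y])\le r(e),\qquad\iota(e)\le R(x,y)=\sum_f\iota(f)^2.
\end{equation}
Contracting $e$ lowers $R(x,y)$ by $\iota(e)^2/r(e)$. Finally, $R(x,y)$ is the number of two-component spanning forests separating $x$ from $y$, divided by the number of spanning trees.

\subsection{Two identities}

For $e\in T$, say that an edge of $G$ \emph{crosses} $e$ if it joins the two components of $T\setminus e$. In particular, $e$ crosses itself. Let $\kappa(e)$ be the number of such edges. For an edge $f$, let $\ell(f)$ be the distance in $T$ between its ends. Define
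\[
\rho(x,y)=\sum_{e\in[x,y]}\frac1{\kappa(e)},\qquad\Gamma(e)=\sum_{f\text{ crossing }e}\frac1{\ell(f)}.
\]

\begin{lemma}\label{lem:ident}
\textup{(i)} $R(x,y)=\E[\rho(x,y)]$.

\textup{(ii)} For every edge $e$ that is not a loop, $\E[\Gamma(e)\ind_{\{e\in T\}}]=1$.
\end{lemma}

\begin{proof}
(i) A forest separating $x$ from $y$, with $\kappa$ edges between its two components, can be written as $T\setminus e$ with $e\in[x,y]$ in exactly $\kappa$ ways.

(ii) The term $f=e$ contributes $\P(e\in T)$. If $f\ne e$ crosses $e$, then $T'=T-e+f$ is a spanning tree not containing $e$. In $T'$, the ends of $e$ are joined by a path with $\ell(f)$ edges, one of which is $f$. Conversely, every tree $T'$ not containing $e$ and every edge $f$ of that path arise exactly once in this way. So the terms $f\ne e$ contribute $\P(e\notin T)$.
\end{proof}

\subsection{The contraction martingale}

Attach independent uniform variables in $[0,1]$ to the edges of $T$. Let $\omega_s$ be the set of edges whose variable is at most $s$. The components of $T\setminus\omega_s$ are called \emph{fragments}. Let $G_s$ be the graph obtained by contracting the edges of $T\setminus\omega_s$, and let $\mathcal G_s$ be generated by the sets $T\setminus\omega_{s'}$ for $s'\ge s$. Given $\mathcal G_s$, the set $\omega_s$ is a uniform spanning tree of $G_s$. Put
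\[
R_s=R_s(x,y)=\frac1s\,R_{G_s}(x,y),
\]
so that $R_1=R(x,y)$. For $e\in\omega_s$, let $\Gamma_s(e)$ be the quantity $\Gamma(e)$ computed for the pair $(G_s,\omega_s)$. Thus
\[
\Gamma_s(e)=\sum_{f\text{ crossing }e}\frac1{\ell_s(f)}\ \geq\ 1,
\]
where $\ell_s(f)$ is the number of edges of $\omega_s$ on the path of $T$ between the ends of $f$.

\begin{proposition}\label{prop:general}
Let $\eta$ be a positive continuous function on $(0,1]$, and set
\[
B_s=\#\Bigl\{e\in\omega_s\cap[x,y]:\ \Gamma_s(e)<\frac1{s\eta(s)}\Bigr\}.
\]
For every $s_0\in(0,1)$,
\[
\frac{\E[(\sqrt{R_{s_0}}-\sqrt{R_1})^2]}{\sqrt{R_1}}\le\int_{s_0}^1\Bigl(\sqrt{2\eta(s)}+\sqrt{2R_1\E[B_s]}\Bigr)\frac{ds}s.
\]
\end{proposition}

\begin{proof}
In this proof, $r(e)$ and $\iota(e)$ refer to the graph $G_s$. In the time $-\log s$, the process $G_s$ is a Markov chain with finitely many states, in which each edge $e$ is contracted at rate $r(e)$. The value $0$ is absorbing for $R_s$. While $R_s>0$, contracting $e$ multiplies $R_s$ by $1-\chi(e)$, where
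\[
\chi(e)=\frac{\iota(e)^2}{r(e)\,sR_s}\in[0,1],\qquad\sum_er(e)\chi(e)=1.
\]
Between jumps, $R_s$ grows exponentially at rate $1$. So $R_s$ is a martingale as $s$ decreases, and the left-hand side of the inequality equals $2(\sqrt{R_1}-\E[\sqrt{R_{s_0}}])$. Apply the generator to $\sqrt{R_s}$ and use $1-\sqrt{1-\chi}-\chi/2\le\chi^2/2$. This yields
\begin{equation}\label{eq:generator}
2\bigl(\sqrt{R_1}-\E[\sqrt{R_{s_0}}]\bigr)\le\int_{s_0}^1\E\Bigl[\sqrt{R_s}\sum_er(e)\chi(e)^2\Bigr]\frac{ds}s.
\end{equation}

Let $\beta(e)$ be the conditional probability, given $\mathcal G_s$, that $e$ is counted in $B_s$. By \eqref{eq:current}, Lemma \ref{lem:ident}(ii) in $G_s$ and Markov's inequality,
\[
\iota(e)\le\P(e\in\omega_s\cap[x,y]\mid\mathcal G_s)\le s\eta(s)+\beta(e).
\]
We split the sum in \eqref{eq:generator} into two parts, each of which is at most $1$. If $\iota(e)\le2s\eta(s)$, then $\chi(e)\le\iota(e)/(sR_s)\le2\eta(s)/R_s$. For the other edges, $r(e)\chi(e)^2\le\iota(e)^2/(sR_s)\le\iota(e)\le2\beta(e)$. Since $1\wedge z\le\sqrt z$, we get
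\[
\sum_er(e)\chi(e)^2\le\sqrt{2\eta(s)/R_s}+\sqrt{2\E[B_s\mid\mathcal G_s]}.
\]
We conclude by the Cauchy--Schwarz inequality and $\E[R_s]=R_1$.
\end{proof}

\section{Tightness of the resistance metric}\label{sec:tight}

We return to the random pair $(G,T)$. Lemma \ref{lem:ident}(i) cannot be applied to two vertices chosen in terms of $T$. We will apply it instead inside subtrees that can be resampled.

Fix $k\ge1$. Call \emph{special} the marks $x_1,\dots,x_k$ and the branch points of the subtree of $T$ that they span. There are at most $2k$ special vertices. The components that remain when they are removed from $T$ are called \emph{pieces}. Let $\Delta_k$ be the largest diameter of a piece for the metric $R$.

\begin{proposition}\label{prop:tight}
For every $\gamma<\delta$, we have $\limsup_nn^{-\delta}\E[\Delta_k]\le Kk^{-\gamma}$, with $K$ independent of $k$. Moreover, $\E[\max_{x,y}R(x,y)]\le Kn^\delta$, and for every $\eps>0$,
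\begin{equation}\label{eq:equi}
\lim_{r\to0}\limsup_{n\to\infty}\P\Bigl(\max_{d_T(x,y)\le r\sqrt n}R(x,y)>\eps a_n\Bigr)=0.
\end{equation}
\end{proposition}

We first treat a single piece. Let $J$ be a fixed union of at most two disjoint arcs, with $2m$ sides in total. We identify $J$ with $\Z/2m\Z$ using the cyclic order. Take a uniform noncrossing matching of $J$, independent of the dissection. It defines a tree $S$ with $m$ edges. Add to $S$ the chords that enclose a subarc of one of the two arcs, and let $\rho_S$ be the metric $\rho$ of the resulting pair.

\begin{lemma}\label{lem:piece}
For every integer $p>2/\delta$, we have $\|\diam\rho_S\|_p\le Km^\delta$.
\end{lemma}

\begin{proof}
Spans and small components now refer to $\Z/2m\Z$. Fix a power of two $w\le m$, and consider the edges of $S$ with span in $[w,2w)$. Let $g(i)$ be the number of enclosed arcs of length at most $w$ that contain $i$ and lie in one of the two arcs of $J$. Put $A(i)=(1+g(i))^{-1/2}$. If one of our edges has sides $i$ and $j$, no arc counted in $g(i)$ contains $j$. So at least $1+\max(g(i),g(j))$ edges cross it, and its $\rho_S$-length is at most $A(i)A(j)$.

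Define
\[
U=\max_{z}\sum_{|i-z|\le2w}A(i)(1+|i-z|)^{-3/4}.
\]
For each power of two $v\le4w$, partition $\Z/2m\Z$ into at most $Km/v$ intervals of length $v$, except for one that may be shorter. Then $U$ is at most $K\sum_vv^{-3/4}\max_I\sum_{i\in I}A(i)$, where $I$ ranges over the partition associated with $v$. Each $I$ is a union of a bounded number of arcs of length at most $w$, to which Lemma \ref{lem:window} applies. As $1/4-\theta/2=\delta/2$, we get
\begin{equation}\label{eq:U}
\|U\|_{2p}\le K\sum_vv^{\delta/2}(m/v)^{1/(2p)}\le Kw^{\delta/2}(m/w)^{1/(2p)}.
\end{equation}

A \emph{chain} is a set of edges whose small components are nested. Let $Y_w$ be the largest $\rho_S$-length of a chain of edges with spans in $[w,2w)$. Then $Y_w^p$ is at most $p!$ times the sum of $\prod_lA(i_l)A(j_l)$ over all nested sequences of $p$ such edges, with repetitions allowed. Here $(i_l,j_l)$ are the sides of the $l$th edge, starting from the outermost one.

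At least $m-1$ sides lie outside the first edge, and at least $w-1$ lie inside the last one. Counting matchings in each region, we see that a given nested sequence of pairs is matched with probability at most
\[
Kw^{-3/2}\prod_{l<p}(1+|i_l-i_{l+1}|+|j_l-j_{l+1}|)^{-3/2}.
\]
We bound $(1+u+u')^{-3/2}$ by $(1+u)^{-3/4}(1+u')^{-3/4}$ and sum over the pairs from the innermost one outward. Each of the $p-1$ inner pairs gives a factor $U^2$. The outermost pair lies within distance $2w$ of one of $Km/w$ fixed centers. Together with the factor $w^{-3/2}$, it therefore gives at most $K(m/w)U^2$. Since $U$ depends only on the dissection, we obtain $\E[Y_w^p]\le K(m/w)\E[U^{2p}]$. By \eqref{eq:U},
\[
\|Y_w\|_p\le Kw^\delta(m/w)^{2/p}.
\]
Every path of $S$ is the union of two chains. Hence $\diam\rho_S\le2\sum_wY_w$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
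A piece is attached to the rest of $T$ by at most two edges, since otherwise it would contain a branch point. Its sides thus form at most two arcs. We use two resampling properties.

First, replace the restriction of $T$ to a piece $S$ by another spanning tree of the induced subgraph $G[S]$. This changes neither the special vertices nor the vertex sets of the pieces. So, given $G$, the marks, these vertex sets and the edges of $T$ outside the pieces, the restriction of $T$ to $S$ is a uniform spanning tree of $G[S]$. By Rayleigh monotonicity, $R\le R_{G[S]}$ on $S$. Lemma \ref{lem:ident}(i) in $G[S]$ now gives
\[
\E[\Delta_k]\le\E\bigl[\max_S\diam\rho_S\bigr].
\]
We have used that omitting some edges of $G[S]$ can only increase $\rho$.

Second, replace the matching of the sides of a piece by another noncrossing matching of the same sides. This changes neither the special vertices nor the sets of sides of the pieces. So, given these sets, Lemma \ref{lem:piece} applies to each piece. Writing $|S|$ for the number of edges of $S$, we get
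\[
\E[\Delta_k]^p\le K\,\E\Bigl[\sum_S|S|^{p\delta}\Bigr]\le Kn\,\E\bigl[\max_S|S|^{p\delta-1}\bigr].
\]
A piece $S$ occupies an arc of length at least $|S|$ that contains no corner of a mark. The largest spacing between $t_1,\dots,t_k$ is $O(\log(k+1)/k)$ in every $L^p$. Taking $p$ large gives the first assertion.

A path of $T$ containing at most one special vertex has $R$-diameter at most $2\Delta_k+2$. With $k=1$, this gives the second assertion. For fixed $k$, the subtree of $\mathcal T_\be$ spanned by $t_1,\dots,t_k$ is binary, has the marks as leaves and has positive edge lengths \cite{Aldous}. Hence
\begin{equation}\label{eq:special}
\lim_{r\to0}\limsup_{n\to\infty}\P\bigl(\text{two distinct special vertices are at distance}\le r\sqrt n\text{ in }T\bigr)=0.
\end{equation}
Letting $r\to0$ and then $k\to\infty$ gives \eqref{eq:equi}.
\end{proof}

\section{Reduction to a finite network}\label{sec:coarse}

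We apply Section \ref{sec:elec} conditionally on $G$, $x_1$ and $x_2$, and we write
\[
s=\lambda/\sqrt n.
\]
The path $[x_1,x_2]$ then contains on the order of $\lambda$ edges of $\omega_s$.

\subsection{Concentration of the martingale}

\begin{proposition}\label{prop:conc}
For every $\eps_0>0$,
\[
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\P\bigl(|R_s(x_1,x_2)-R(x_1,x_2)|>\eps_0a_n\bigr)=0.
\]
\end{proposition}

\begin{proof}
Since $\theta<1/2$, we can fix $b$ with $2<b<\min(4,1/\theta)$. Then fix $a>0$ with $(1-2a)b/2>1$. Finally, fix $\eps>0$ so small that $\gamma:=b(1/2-\eps)-1$ satisfies $3\eps<a\gamma$. Note that $0<\gamma<1$.

We use Proposition \ref{prop:general} with $\eta(s)=n^\delta\lambda^{-\eps}$. Then $B_s$ counts the edges $e\in\omega_s\cap[x_1,x_2]$ with
\begin{equation}\label{eq:bad}
\Gamma_s(e)<n^\theta\lambda^{\eps-1}.
\end{equation}
We claim that there are $\eps'>0$ and $\lambda_0$ such that
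\begin{equation}\label{eq:claim}
\E[B_s]\le K\lambda^{-\eps'}\qquad\text{for }\lambda_0\le\lambda\le\sqrt n.
\end{equation}
Assume this for the moment. Average the bound of Proposition \ref{prop:general}, using the Cauchy--Schwarz inequality and $\E[R_1]\le Kn^\delta$. We get
\[
\E\Bigl[\frac{(\sqrt{R_s}-\sqrt{R_1})^2}{\sqrt{R_1}}\,\ind_{\{x_1\ne x_2\}}\Bigr]\le Kn^{\delta/2}\bigl(\lambda^{-\eps/2}+\lambda^{-\eps'/2}\bigr).
\]
The proposition follows, because $R_1/n^\delta$ is tight.

We now prove \eqref{eq:claim}. Since $\Gamma_s\ge1$, we may assume $n^\theta\lambda^{\eps-1}>1$. Then $v_0:=\lambda^{a-1}\ge n^{-\theta}$. Consider an edge of $T$ with span $\ell$, and put
\[
v_1=\min\bigl(\lambda^{-a},(\ell/4n)^{1/b}\bigr).
\]
Say that a side of this edge is \emph{well covered} if, for some integer $u=vn^\theta$ with $v\in[v_0,v_1]$, it belongs to at least $u$ enclosed arcs of length at most $nv^b$.

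\emph{Edges with no well covered side.} The two events concern disjoint windows of radius $\ell/4$, and both windows lie in an arc of length at most $9N/10$. If $\ell\ge4n(2v_0)^b$ and $\lambda$ is large, then $v_1\ge2v_0$. By Lemmas \ref{lem:free} and \ref{lem:renewal}(ii), given the matching and the marks, the probability that neither side is well covered is then at most
\[
K\bigl(1\wedge v_0v_1^{-b\theta}\bigr)^2\le K\bigl(\lambda^{2a-1}(\ell/n)^{-\theta}\bigr)^{b/2}.
\]
By \eqref{eq:spans} and $b\theta<1$, the expected number of such edges in $\omega_s\cap[x_1,x_2]$ is at most
\[
Ks\Bigl(\sum_{\ell<4n(2v_0)^b}\ell^{-1/2}+\lambda^{(2a-1)b/2}\sum_{\ell\le n}\ell^{-1/2}(\ell/n)^{-b\theta/2}\Bigr)\le K\lambda^{1-(1-2a)b/2}.
\]
The exponent of $\lambda$ is negative.

\emph{Edges with a well covered side.} Condition on the matching, the dissection and the marks, and suppose that $\Xi_\eps\le\lambda^\eps$. Let $e$ have a well covered side, with associated $u$ and $v$. The $u$ corresponding chords cross $e$. By \eqref{eq:holder}, the ends of each such chord $f$ are at distance at most $\lambda^\eps\sqrt n\,v^{1+\gamma}$ in $T$. Given $e\in\omega_s$, the variable $\ell_s(f)-1$ is therefore binomial with mean at most
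\[
\lambda^{1+\eps}v^{1+\gamma}\le\lambda^{1-2\eps}v=:L,
\]
where we used $v\le\lambda^{-a}$. Since $v\ge v_0$, we have $L\ge\lambda^\eps$. So $\ell_s(f)>3L$ has probability at most $\exp(-\lambda^\eps/3)$. Outside an event of probability at most $2\exp(-\lambda^\eps/3)$, at least half of the $u$ chords satisfy $\ell_s(f)\le3L$. In that case,
\[
\Gamma_s(e)\ge\frac u{6L}=\frac16\,n^\theta\lambda^{2\eps-1},
\]
and \eqref{eq:bad} fails for large $\lambda$. As $s\,d_T(x_1,x_2)\le\lambda\Xi_\eps$, these edges contribute to $\E[B_s]$ at most
\[
\lambda\,\E\bigl[\Xi_\eps\bigl(\ind_{\{\Xi_\eps>\lambda^\eps\}}+2e^{-\lambda^\eps/3}\bigr)\bigr]\le K/\lambda.
\]
This proves \eqref{eq:claim}.
\end{proof}

\subsection{Removing small fragments}

For fixed $\lambda$, the graph $G_s$ still has about $\lambda\sqrt n$ vertices. For $m\in(0,1/2)$, let $\omega_s^m$ be the set of edges of $\omega_s$ with span at least $mn$. Let $\mathcal N_{k,m}$ be the graph whose vertices are the components of $T\setminus\omega_s^m$ containing at least one of $x_1,\dots,x_k$, and whose edges are the edges of $G$ between these components. Let $R_s^{k,m}\in[0,\infty]$ be $1/s$ times the effective resistance between $x_1$ and $x_2$ in $\mathcal N_{k,m}$.

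\begin{proposition}\label{prop:finite}
For all $\lambda,\eps>0$,
\[
\lim_{k\to\infty}\limsup_{m\to0}\limsup_{n\to\infty}\P\bigl(|R_s^{k,m}-R_s(x_1,x_2)|>\eps a_n\bigr)=0.
\]
\end{proposition}

\begin{proof}
Since $\E[R_s]\le Kn^\delta$, it suffices to control relative errors. Write $\Xi=\Xi_{1/6}$. Let $\mathcal N_k$ be the subgraph of $G_s$ induced by the fragments containing one of $x_1,\dots,x_k$.

We first compare $G_s$ with $\mathcal N_k$. Let $\xi_k$ be the sum of the currents $\iota(e)$ over the edges of $G_s$ not in $\mathcal N_k$. The unit current flow is a convex combination of paths that follow the direction of the current. Discard the paths that leave $\mathcal N_k$. What remains is a flow of strength at least $1-\xi_k$ whose energy is no larger. By Thomson's principle, when $\xi_k<1$,
\[
R_{G_s}(x_1,x_2)\le R_{\mathcal N_k}(x_1,x_2)\le(1-\xi_k)^{-2}R_{G_s}(x_1,x_2).
\]
By \eqref{eq:current}, $\E[\xi_k]$ is at most the expected number of edges $e\in\omega_s\cap[x_1,x_2]$ having an end $z$ whose fragment contains no mark.

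Let $r\in(0,1)$. By \eqref{eq:spans}, the edges with span less than $rn$ contribute at most $K\lambda r^{1/2}$. For any other edge, follow the contour from $z$ for $\lfloor rn\rfloor$ corners inside its component of $T\setminus e$. We visit at least $rn/3$ vertices, all within distance $\Xi\sqrt n\,r^{1/3}$ of $z$. One of $x_3,\dots,x_k$ is among them, except with probability at most $e^{-(k-2)r/4}$. The path from $z$ to this mark meets $\omega_s$ with conditional probability at most $\lambda\Xi r^{1/3}$. Thus
\[
\E[\xi_k]\le K\lambda\bigl(r^{1/2}+e^{-(k-2)r/4}+\lambda r^{1/3}\bigr).
\]
It follows that $\lim_k\limsup_n\E[\xi_k]=0$.

We next compare $\mathcal N_k$ with $\mathcal N_{k,m}$. Call a vertex \emph{lost} if it lies in the small component of an edge of $\omega_s\setminus\omega_s^m$. Two vertices that are not lost belong to the same fragment if and only if they belong to the same component of $T\setminus\omega_s^m$. The edges of span less than $mn$ whose small component contains a given vertex lie on a path of length at most $\Xi\sqrt n\,m^{1/3}$. So, given $G$, $T$, the marks and $\omega_s^m$, each vertex is lost with probability at most $\lambda\Xi m^{1/3}$.

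Fix $k$ and $\eps'>0$. By Markov's inequality, the following holds with probability tending to $1$ as $m\to0$, uniformly in $n$. No mark is lost, and for each pair of vertices of $\mathcal N_{k,m}$, at most a proportion $\eps'$ of the edges joining them have a lost end. On this event, the vertices of $\mathcal N_k$ and $\mathcal N_{k,m}$ correspond, and the ratios of their conductances lie in $[1-\eps',1]$. The effective resistances then agree up to the same factor.
\end{proof}

\section{Asymptotics for large maps}\label{sec:asympt}

\subsection{Convergence of the resistance metric}

For $t,t'\in\Sc$, put $D_n(t,t')=a_n^{-1}R(\pi(\lfloor Nt\rfloor),\pi(\lfloor Nt'\rfloor))$.

\begin{theorem}\label{thm:metric}
There is a continuous random pseudo-metric $D$ on $\Sc$ such that $D_n\to D$ in distribution for the uniform norm, jointly with \eqref{eq:coding}. It is a measurable function of $(\be,H)$ and depends on the weights only through $\alpha$.

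Let $(\bM,D)$ be the quotient metric space and let $\Vol$ be the image of Lebesgue measure. Let $\mathrm{vol}_n$ be either the uniform probability measure on $V(M_n)$ or the one proportional to degrees. Then
\[
\bigl(V(M_n),\,a_n^{-1}R,\,\mathrm{vol}_n\bigr)\ \xrightarrow[n\to\infty]{(d)}\ (\bM,D,\Vol)
\]
in the Gromov--Hausdorff--Prokhorov sense.
\end{theorem}

\begin{proof}
By \eqref{eq:equi} and \eqref{eq:coding}, the sequence $(D_n)$ is tight and its limit points are continuous. Let $(\be,H,D)$ be a joint limit along a subsequence.

Fix $\lambda$, $k$ and $m$. We record each edge of $\omega_s^m$ by the pair of its sides, divided by $N$. Edges of $T$ correspond to the excursion intervals of its contour function above integer levels, and each belongs to $\omega_s$ with probability $s=\nu/\sqrt{2n}$, where $\nu=\sqrt2\lambda$. The conditional intensity of our point process therefore converges to
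\[
\nu\int_0^\infty dy\sum_{(g,d)}\delta_{(g,d)}.
\]
The sum is over the excursion intervals $(g,d)$ of $\be$ above level $y$ with $m/2\le d-g\le1-m/2$. Indeed, at each level there are at most $2/m$ such intervals, and they converge at almost every level. We exclude here the countably many values of $m$ for which the extreme lengths are charged with positive probability.

So the point process converges jointly with $(\be,H,D)$. Given this triple, its limit is Poisson with the above finite intensity, and $t_1,t_2,\dots$ are independent uniform variables.

The sides of the edges of $\omega_s^m$ divide the corners into finitely many intervals. Each component of $T\setminus\omega_s^m$ corresponds to a union of these intervals. Let $i,i',j,j'$ be sides in cyclic order. The number of chords from the corners between $i$ and $i'$ to the corners between $j$ and $j'$ is
\begin{equation}\label{eq:four}
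\tfrac12\bigl(h(i,j)+h(i',j')-h(i,j')-h(i',j)\bigr).
\end{equation}
At most one edge of $T$ joins two given components. Also, $sa_nc_0n^\theta=\nu$. By \eqref{eq:coding}, the conductances of $\mathcal N_{k,m}$ multiplied by $sa_n$ converge to $\nu$ times finite sums of expressions \eqref{eq:four}, with $d_H$ in place of $h$. On a finite set, effective conductance is a continuous function of the conductances. Hence $R_s^{k,m}/a_n$ converges jointly, in $[0,\infty]$, to a variable $Y_{\lambda,k,m}$.

This variable is an explicit function of $H$, the Poisson process and $t_1,\dots,t_k$. Its conditional law given $(\be,H,D,t_1,t_2)$ is thus a function of $(\be,H,t_1,t_2)$ alone, and it depends neither on the subsequence nor on the weights. By Propositions \ref{prop:conc} and \ref{prop:finite}, $Y_{\lambda,k,m}$ tends to $D(t_1,t_2)$ in probability when $m\to0$, then $k\to\infty$, then $\lambda\to\infty$. Its conditional median therefore does too. So $D(t_1,t_2)$ is a fixed measurable function of $(\be,H,t_1,t_2)$. By continuity, this determines $D$, and the whole sequence converges.

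The last assertion follows from the uniform convergence of $D_n$ and the convergence of the measures on corners noted in Section \ref{sec:known}.
\end{proof}

\subsection{Volume growth and dimension}

Let $V(x,r)$ be the volume of the open ball $B(x,r)$ of $\bM$.

\begin{theorem}\label{thm:dim}
Almost surely, the Hausdorff and box dimensions of $(\bM,D)$ equal $1/\delta=2\alpha/(2-\alpha)$, and $V(x,r)=r^{1/\delta+o(1)}$ as $r\downarrow0$ for $\Vol$-almost every $x$.
\end{theorem}

\begin{proof}
Every vertex is within resistance $\Delta_k+1$ of a special vertex. Apply Proposition \ref{prop:tight}, Markov's inequality and the Borel--Cantelli lemma along powers of two. We find that, almost surely, for every $\eps>0$ and all small $r$, the space $\bM$ is covered by $r^{-1/\delta-\eps}$ balls of radius $r/8$. This bounds the upper box dimension. It also gives $\Vol\{x:V(x,r)<r^{1/\delta+2\eps}\}\le r^\eps$. The lower bound on $V(x,r)$ at almost every $x$ follows by summing over dyadic $r$.

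It remains to prove the upper bound on $V(x,r)$. By the mass distribution principle, this will also bound the Hausdorff dimension from below.

Fix a small $\eps>0$ and put $v(r)=r^{1/\delta-3\eps}$. Let $\mathcal R$ be a finite subset of $(0,r_0]$, and let $\mathrm{vol}_n$ be the uniform measure. Condition on $(G,x_1)$, and suppose that for some $r\in\mathcal R$ the $R$-ball of radius $ra_n$ around $x_1$ has measure greater than $2v(r)$. By Lemma \ref{lem:ident}(i), each vertex $y$ of this ball satisfies $\rho(x_1,y)<4ra_n$ with conditional probability at least $3/4$. So at least half of them do, with conditional probability at least $1/2$. Hence
\begin{multline}\label{eq:transfer}
\P\bigl(\exists r\in\mathcal R:\mathrm{vol}_n(B_R(x_1,ra_n))>2v(r)\bigr)\\
\le2\,\P\bigl(\exists r\in\mathcal R:\mathrm{vol}_n(B_\rho(x_1,4ra_n))>v(r)\bigr).
\end{multline}

Put $y=r^{1/(2\delta)-\eps}$, and let $I_r$ be the component of $\{\be>\be(t_1)-2y\}$ containing $t_1$. Brownian motion almost surely descends by $2y$ within time $y^{2-o(1)}$ as $y\to0$. So $|I_r|\le y^{2-o(1)}$, and the H\"older continuity of $H$ shows that the $d_H$-diameter $\Lambda_r$ of $I_r$ is at most $y^{2\theta-o(1)}$. Since $1-2\theta=2\delta$, we have almost surely, for all small $r$,
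\begin{equation}\label{eq:goodr}
2y<\be(t_1),\qquad|I_r|<v(r),\qquad y/\Lambda_r>4r.
\end{equation}
Consider the first $\lfloor y\sqrt{2n}\rfloor$ edges of the path from $x_1$ to the root of $T$. By \eqref{eq:kappa} and \eqref{eq:coding}, their total $\rho$-length is asymptotically at least $a_ny/\Lambda_r$. The subtree cut off by the last of them has measure asymptotically at most $|I_r|$. So the upper limit of the right-hand side of \eqref{eq:transfer} is at most twice the probability that \eqref{eq:goodr} fails for some $r\le r_0$.

This bound does not depend on $\mathcal R$ and tends to $0$ with $r_0$. Volumes of open balls are lower semicontinuous under our convergence. Hence, almost surely, the ball of radius $r$ around the image of $t_1$ has volume at most $2v(r)$ for all small rational $r$.
\end{proof}

\subsection{Random walk and spectral dimension}

We recall what we need about resistance forms. A \emph{resistance metric} is a metric whose restriction to each finite set is the effective resistance of a network on that set. On a compact space, it determines a regular resistance form $(\mathcal E,\mathcal F)$, which satisfies
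\begin{equation}\label{eq:resform}
|f(x)-f(y)|^2\le D(x,y)\,\mathcal E(f).
\end{equation}
Given a finite measure of full support, this is a regular Dirichlet form, and the associated process has a continuous heat kernel \cite{Kig1,Kig2}.

We use Croydon's theorem \cite[Theorem 1.2]{Croydon} in the compact case. It states that if such spaces converge in the pointed Gromov--Hausdorff--Prokhorov sense to a space of the same kind, they can be embedded isometrically in a common space so that the processes started from the distinguished points converge in law for the Skorokhod topology.

Let $(Y^n_k)_{k\geq0}$ be the walk on $M_n$ that starts at the origin of the root edge and follows a uniformly chosen incident half-edge at each step.

\begin{theorem}\label{thm:walk}
Almost surely, $D$ is a resistance metric on $\bM$, and the process $(Y_t)_{t\geq0}$ associated with $(\bM,D,\Vol)$ has continuous paths.

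The spaces of Theorem \ref{thm:metric} can be coupled and embedded isometrically in a common space so that, almost surely, the conditional law of
\[
\bigl(Y^n_{\lfloor c_2n^{1/\alpha+1/2}\,t\rfloor}\bigr)_{t\ge0}
\]
given $M_n$ converges to that of $Y$, started from a point sampled according to $\Vol$.

Almost surely, for $\Vol$-almost every $x$, the heat kernel of $Y$ satisfies
\[
\lim_{t\downarrow0}\frac{-2\log p_t(x,x)}{\log t}=\frac2{1+\delta}=\frac{4\alpha}{\alpha+2}.
\]
\end{theorem}

\begin{proof}
By the Skorokhod representation theorem, we may assume that the convergence in Theorem \ref{thm:metric} is almost sure. Approximate finitely many distinct points of $\bM$ by vertices, and reduce the rescaled network to these vertices. Each conductance of the reduced network is at most the inverse of the corresponding effective resistance, so it stays bounded. Any limit of these networks has $D$ as its effective resistance. Thus $D$ is a resistance metric. Clearly $\Vol$ has full support.

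Given the unrooted map, the origin of the root edge has the normalized degree measure as its law. For this measure and the metric $R/a_n$, the associated process is the walk that jumps at rate $2a_n\#E(M_n)\sim c_2n^{1+\delta}$. Croydon's theorem gives its convergence. We may also apply that theorem with any point of $\bM$ as the limiting starting point. The jumps have size at most $1/a_n$, so $Y$ has continuous paths from every starting point. The law of large numbers for the jump times then gives the convergence in discrete time. Continuity of paths also implies that $\mathcal E$ is local \cite[Theorem 4.5.1]{FOT}.

To compute the spectral dimension, we use the resolvent density
\[
g_u(x)=\int_0^\infty e^{-ut}p_t(x,x)\,dt=\sup_{f\in\mathcal F\setminus\{0\}}\frac{f(x)^2}{\mathcal E(f)+u\int f^2\,d\!\Vol}.
\]
Averaging \eqref{eq:resform} over $B(x,r)$ gives
\begin{equation}\label{eq:gup}
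g_u(x)\le2r+\frac2{uV(x,r)}.
\end{equation}

For the lower bound, fix $\eps>0$. Let $Z_r$ be the set of centers of a covering by at most $r^{-1/\delta-\eps}$ balls of radius $r/8$, and put $n_r(x)=\#(Z_r\cap B(x,3r))$. Consider the set $\{x:V(x,6r)\le r^{1/\delta-\eps}\}$. Any ball of radius $3r$ that meets it has volume at most $r^{1/\delta-\eps}$, so the integral of $n_r$ over this set is at most $r^{-2\eps}$. By Theorem \ref{thm:dim} and the Borel--Cantelli lemma, almost every $x$ satisfies $n_r(x)\le r^{-3\eps}$ for all small dyadic $r$.

We build a test function by a standard method (compare \cite{Kig2}). For $z\in Z_r\cap B(x,3r)$ with $D(x,z)\ge r/2$, let $f_z$ be the harmonic function with $f_z(x)=1$ and $f_z(z)=0$. Its energy is at most $2/r$, so \eqref{eq:resform} gives $f_z\le1/2$ on $B(z,r/8)$. The function $f=1\wedge\min_z(2f_z-1)^+$ equals $1$ at $x$, vanishes on $\{r\le D(x,\cdot)\le2r\}$, and has energy at most $8n_r(x)/r$. By regularity and locality, $f\ind_{B(x,r)}$ belongs to $\mathcal F$ and its energy is no larger. Hence
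\begin{equation}\label{eq:glow}
g_u(x)\ge\bigl(8r^{-1-3\eps}+uV(x,r)\bigr)^{-1}.
\end{equation}

Put $\beta=\delta/(1+\delta)$, and take $r$ of order $u^{-\beta}$ in \eqref{eq:gup} and \eqref{eq:glow}. We get $g_u(x)=u^{-\beta+o(1)}$ as $u\to\infty$. Since $p_t(x,x)$ is nonincreasing in $t$,
\[
t\,p_t(x,x)\le e\,g_{1/t}(x),\qquad g_u(x)\le e\,g_{1/t}(x)+p_t(x,x)/u.
\]
Use the second inequality with $u=t^{-1+\eps}$ and let $\eps\to0$. Together, the two bounds give $p_t(x,x)=t^{\beta-1+o(1)}$.
\end{proof}

\section{The topology of the limit}\label{sec:topo}

\subsection{Gluing a tree to a looptree}

Write $s\sim t$ if $d_\be(s,t)=0$. The classes with more than one element form the \emph{skeleton} of $\mathcal T_\be$.

We recall some facts about the classes of $\{d_H=0\}$; see \cite{DLG1,DLG2,K2}. Each has one, two or infinitely many points. The infinite classes are indexed by the jump times $u$ of $X$. The class $F_u$ is the closure of the set of first passage times of $X$, after time $u$, below the levels in $(X_{u-},X_u)$. It is a Cantor set. Like the range of a stable subordinator of index $1/\alpha$, it has box dimension $1/\alpha$. The union of the sets $F_u$ is dense in $\Sc$, and the corresponding points of $\mathcal T_H$ are dense in every nontrivial segment.

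A \emph{gap} of a class is a component of its complement in $\Sc$. Write $s\simeq t$ if $s=t$, or if $s$ and $t$ are the ends of a gap of some class. This is a closed equivalence relation, and $\Sc/\!\simeq$ is the stable looptree of \cite{CK}. Viewing $\Sc$ as the unit circle, the segments $[s,t]$ with $s\simeq t$ form the stable lamination $\mathcal L$ of the disk. Its faces are the interiors of the convex hulls of the sets $F_u$. Kortchemski \cite{K2} proves that our dissections converge in law to $\mathcal L$ for the Hausdorff distance, and that the set of ends of the nontrivial segments of $\mathcal L$ has Hausdorff dimension $\theta$.

\begin{lemma}\label{lem:avoid}
Almost surely, no point of $\Sc$ has a nontrivial class for both $\sim$ and $\simeq$. If $\alpha>4/3$, then almost surely no two distinct points of $\bigcup_uF_u$ are related by $\sim$.
\end{lemma}

\begin{proof}
Condition on $X$. Fix $\gamma<1/2$ and $\eta>0$. We work on the event that the $\gamma$-H\"older constant of $\be$ is below a fixed bound. We consider pairs $s\sim t$ such that $s$, $t$ and $0$ are at mutual distances at least $\eta$.

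Suppose that $s$ lies in a given interval of small length $\eps$. Then the value of $\be$ at the center of this interval exceeds its minimum over an adjacent interval of length $\eta/2$ by at most $K\eps^\gamma$. This has probability $O(\eps^\gamma)$. Since $\theta<1/2$, a covering argument gives the first assertion.

Suppose that $(s,t)$ lies in a given square of side $\eps$ with center $(s_0,t_0)$. Then $d_\be(s_0,t_0)\le K\eps^\gamma$. By invariance under rerooting, $d_\be(s_0,t_0)$ has the law of $\be(|t_0-s_0|)$, so this has probability $O(\eps^{3\gamma})$. Each product $F_u\times F_{u'}$ has upper box dimension at most $2/\alpha$, which is less than $3/2$ when $\alpha>4/3$.
\end{proof}

By the lemma, the union of $\sim$ and $\simeq$ is a closed equivalence relation. We denote it by $\approx$, and we let $Q=\Sc/\!\approx$, which is compact and metrizable.

\begin{theorem}\label{thm:topo}
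Almost surely, $D(s,t)=0$ if and only if $s\approx t$, so that $\bM$ is homeomorphic to $Q$. If $\alpha>4/3$, then $\bM$ is almost surely homeomorphic to the Sierpi\'nski carpet.
\end{theorem}

\subsection{The identified points}

We use the Skorokhod representation theorem to make the joint convergences in this subsection almost sure.

\begin{lemma}\label{lem:chords}
Almost surely, two distinct points $s,t$ satisfy $s\simeq t$ if and only if $[s,t]$ is a subsequential limit of chords of the dissections.
\end{lemma}

\begin{proof}
Suppose that $(s,t)$ is a gap of a class with image $z\in\mathcal T_H$. For small $\eps>0$, the image of $[s+\eps,t-\eps]$ is a compact subtree of one component of $\mathcal T_H\setminus\{z\}$. The image of the complement of $(s,t)$ avoids this component. So the segment of $\mathcal T_H$ between $s+\eps$ and $t-\eps$ is disjoint from the segment between $t+\eps$ and $s-\eps$. Their distance is the expression \eqref{eq:four} for $d_H$ and the four points $s\pm\eps$, $t\pm\eps$. It is positive, so for large $n$ some chord joins the $\eps$-neighborhoods of $s$ and $t$.

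It follows that any joint limit of the dissections contains $\mathcal L$. It has the same law as $\mathcal L$, and so it equals $\mathcal L$. We may therefore include the convergence of the dissections to $\mathcal L$ in our coupling. A nontrivial limit of chords is then contained in $\mathcal L$. By the first part, it crosses no segment of $\mathcal L$, and hence it is one of these segments.
\end{proof}

The ends of a chord are at resistance at most $1$, so $s\simeq t$ implies $D(s,t)=0$. By \eqref{eq:equi}, so does $s\sim t$. We obtain a continuous surjection $\Phi:Q\to\bM$.

\begin{lemma}\label{lem:connected}
Almost surely, every fiber of $\Phi$ is connected.
\end{lemma}

\begin{proof}
Let $E_n(\eta,\eps)$ be the event that any two vertices $x,y$ with $R(x,y)\le\eta a_n$ are joined by a path of $G$ staying within resistance $\eps a_n$ of $x$. If it fails, choose a counterexample $(x,y)$ as a function of $G$. By Lemma \ref{lem:ident}(i), with conditional probability at least $1/2$,
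\[
d_T(x,y)\le\rho(x,y)\max_e\kappa(e)\le2\eta a_n\max_e\kappa(e).
\]
On the other hand, $[x,y]$ contains a vertex at resistance greater than $\eps a_n$ from $x$. Since $a_n\max_e\kappa(e)/\sqrt n$ is tight, \eqref{eq:equi} gives $\lim_{\eta\to0}\liminf_n\P(E_n(\eta,\eps))=1$. Almost surely, therefore, for every $\eps$ there is an $\eta$ such that $E_n(\eta,\eps)$ holds for infinitely many $n$.

Let $D(s,t)=0$. For these $n$, take such a path between $\pi(\lfloor Ns\rfloor)$ and $\pi(\lfloor Nt\rfloor)$. Consider the set of all corners of its vertices, divided by $N$, and let $C_\eps\subset\Sc$ be a Hausdorff limit point. This set contains $s$ and $t$, and $D(s,\cdot)\le\eps$ on it.

The image of $C_\eps$ in $Q$ is connected. Indeed, split $C_\eps$ into two disjoint nonempty compact sets. For each large $n$ in our subsequence, the path provides a corner near the first set and a corner near the second which are adjacent, or belong to the same vertex, or are joined by a chord. By \eqref{eq:coding} and Lemma \ref{lem:chords}, the two sets contain $\approx$-equivalent points.

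As $\eps\to0$, a Hausdorff limit point of these images is a connected subset of the fiber. It contains the classes of $s$ and $t$.
\end{proof}

\begin{lemma}\label{lem:separate}
The following hold almost surely.

\textup{(i)} Distinct points of the skeleton of $\mathcal T_\be$ have distinct images in $\bM$.

\textup{(ii)} Every nonempty relatively open subset of a set $F_u$ has positive $D$-diameter.
\end{lemma}

\begin{proof}
(i) Let $P=[x_1,x_2]$ and $P'=[x_3,x_4]$. Condition on $G$, the marks, $P$ and $P'$, and suppose that the two paths have no common vertex. The rest of $T$ is then a uniform spanning tree of the graph in which $P$ and $P'$ are each contracted to a point. Let $R(P,P')$ be the resistance between these two points. It is a lower bound for $R(x,x')$ whenever $x\in P$ and $x'\in P'$. Lemma \ref{lem:ident}(i) in the contracted graph gives
\[
\P\bigl(P\cap P'=\varnothing,\ R(P,P')\le\eta a_n\bigr)\le2\,\P\bigl(0<d_T(P,P')\le2\eta a_n\max_e\kappa(e)\bigr).
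\]
By \eqref{eq:special}, the upper limit in $n$ of the right-hand side tends to $0$ with $\eta$. So two disjoint segments of $\mathcal T_\be$ with ends among $t_1,t_2,\dots$ have disjoint images in $\bM$. The marks are dense, so every skeleton point lies on arbitrarily short segments of this kind. This proves (i).

(ii) Fix $j\geq1$. Choose a sequence of independent uniform corners of the $j$th largest face of $G$, breaking ties with the labels. Given $G$, the corresponding vertices $y_1,y_2,\dots$ are independent of $T$. As above,
\[
\P\bigl(R(y_1,y_2)\le\eta a_n\bigr)\le2\,\P\bigl(d_T(y_1,y_2)\le2\eta a_n\max_e\kappa(e)\bigr).
\]
The corners of a face are given by the successive first passage times of the Lukasiewicz path after the corresponding jump \cite[Section 1.3]{K2}. Let $u$ be the time of the $j$th largest jump of $X$. The positions of our corners then converge to the first passage times of $X$ below independent uniform levels in $(X_{u-},X_u)$. These points are distinct, dense in $F_u$ and independent of $\be$. Their mutual $d_\be$-distances are thus positive. By the last display, so are their mutual $D$-distances.
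\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:topo}]
Suppose that a fiber of $\Phi$ has more than one point. By Lemma \ref{lem:connected}, it is a continuum. By Lemma \ref{lem:separate}(i), it contains at most one skeleton point. So it contains a nontrivial subcontinuum $C$ with no skeleton point. On the preimage $\widetilde C\subset\Sc$, the relations $\approx$ and $\simeq$ coincide.

Pick $s,t\in\widetilde C$ with $s\not\simeq t$. There is a set $F_u$ such that $s$ and $t$ do not lie in the closure of the same gap of $F_u$. If $d_H(s,t)=0$, we take their common class. Otherwise, we take an infinite class lying strictly between them in $\mathcal T_H$.

Collapse the closure of each gap of $F_u$ to a point. This maps $\Sc$ continuously onto a topological circle $\Sc_u$, and the map is constant on the classes of $\simeq$. The image of $C$ in $\Sc_u$ is connected and has at least two points, so it contains an arc. The points of $F_u$ that are not ends of gaps are dense in $F_u$, and each is alone in its fiber. The closed set $\widetilde C$ therefore contains a nonempty relatively open subset of $F_u$. This contradicts Lemma \ref{lem:separate}(ii). Thus $\Phi$ is injective, and it is a homeomorphism.

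Now let $\alpha>4/3$. Form a sphere by gluing two closed disks along $\Sc$. Partition the lower disk into the convex hulls of the classes of $\sim$, as in \cite{LGP}. Partition the upper disk into the segments of $\mathcal L$ and the individual points of its faces. By Lemma \ref{lem:avoid}, the nontrivial elements of the two partitions are disjoint. We obtain a closed equivalence relation on the sphere, whose classes are continua that do not separate it. By Moore's theorem, the quotient is a sphere. The space $Q$ is homeomorphic to the complement, in this sphere, of the images of the faces of $\mathcal L$.

By the second part of Lemma \ref{lem:avoid}, the image of $F_u$ is a copy of the circle $\Sc_u$, and these curves are disjoint for different $u$. The images of the faces are therefore Jordan domains with pairwise disjoint closures. Their boundaries are dense in $Q$, so $Q$ has empty interior.

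Their diameters also tend to $0$. Indeed, the areas of distinct faces tend to $0$, so any sequence of them has a subsequence converging to a point or to a segment $[s,t]$. In the second case, $(s,t)$ is a limit of ends of gaps, so $s\simeq t$ and the segment is collapsed in the quotient.

Whyburn's theorem \cite{Whyburn} states that the complement in the sphere of a sequence of Jordan domains with disjoint closures, dense union and diameters tending to $0$ is a Sierpi\'nski carpet. This completes the proof.
\end{proof}

\section{Discussion}\label{sec:disc}

This section is informal. The number of spanning trees is the determinant of the Laplacian with its zero mode removed. In physical terms, our maps are surfaces with holes carrying a free fermionic field, with free boundary conditions along the holes. The exponents interpolate between two known cases. As $\alpha\downarrow1$, the resistance exponent tends to $1/2$ and the spectral dimension to $4/3$, which are the values for the Brownian tree. As $\alpha\uparrow2$, they tend to $0$ and $2$, the values for tree-weighted maps with small faces \cite{GM}. The carpets of Theorem \ref{thm:topo} realize every spectral dimension in $(8/5,2)$.

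We expect that the holes touch when $\alpha<4/3$, so that $4/3$ plays the role that $3/2$ has in \cite{CMR}. We have not proved this, and the value $\alpha=4/3$ is also open. Another question is whether the graph distance on $M_n$ has a scaling limit on the same space $Q$.

Finally, Proposition \ref{prop:general} holds for every finite graph. For the unweighted maps of \cite{LGM}, it turns the concentration of the resistance into a question about local bottlenecks of the uniform spanning tree. What is missing there is a description of that tree as precise as the one given by Mullin's bijection.

\end{document}
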